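\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=27mm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\ii}{{\rm i}}
\newcommand{\W}{\mathcal W}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\Q}{\mathcal Q}
\newcommand{\pa}{\partial}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{\bf Persistence of most invariant tori of the KdV equation\\ under Hamiltonian perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
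{\bf Abstract.}
We prove a KAM theorem for the infinite gap solutions of the KdV equation on the circle. Let the mean and the KdV actions be chosen independently at random, with arbitrary size and a prescribed exponential or stretched exponential decay. For any analytic semilinear Hamiltonian perturbation of size $\e$, the corresponding invariant torus persists with probability tending to one as $\e\to0$. The perturbed torus is Lagrangian, has exactly the given actions, and carries almost periodic solutions with rationally independent frequencies. No external parameters are used.

\tableofcontents

\section{Introduction}\label{sec1}

We study Hamiltonian perturbations of the Korteweg-de Vries (KdV) equation,
\begin{equation}\label{pde}
\pa_tu=-\pa_x^3u+6u\pa_xu+\e\,\pa_x\big(\pa_uf(x,u)\big),\qquad x\in\T:=\R/2\pi\Z,
\end{equation}
where $f:\T\times\R\to\R$ is real analytic. For $\e=0$ the phase space is filled with invariant tori. The KAM theorems known for \eqref{pde} concern the finite gap tori, which are exceptional among them. We show that the typical, infinite dimensional ones persist as well.

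The statement requires some notation. We write $[u]=\frac1{2\pi}\int_\T u\,dx$, $e_n=e^{\ii nx}$ and $\tau_su=u(\cdot+s)$. The norm of the Sobolev space $H^s$ is $\|\cdot\|_s$, the subspace of functions with zero mean is $H^s_0$, and $h^s_0$ is the space of their Fourier coefficients. Equation \eqref{pde} preserves $[u]$. It is Hamiltonian with respect to
\[
\W(v,w)=[\,w\,\pa_x^{-1}v\,],\qquad H(u)=\big[\tfrac12u_x^2+u^3+\e f(x,u)\big],
\]
where $\pa_x^{-1}e_n=e_n/(\ii n)$ and $\pa_x^{-1}1=0$. Let $\Psi:h^0_0\to H^0_0$ be the inverse of the Birkhoff map of KdV (cf.\ Appendix \ref{appA}). The actions of $u=c+\Psi(z)$ are $I_n=z_nz_{-n}/n$, $n\ge1$, and we put $I_0=c$. For $\xi=(\xi_n)_{n\ge0}\in\R\times\R_{>0}^\N$, the torus $\{I=\xi\}$ is parametrized by
\[
U^{kdv}_\xi(\theta)=\xi_0+\Psi(z),\qquad z_{\pm n}=\sqrt{n\xi_n}\,e^{\pm\ii\theta_n},\qquad\theta\in\T^\N .
\]
The KdV flow on it is $\theta\mapsto\theta+t\omega^{kdv}(\xi)$. Here $\T^\N$ has the product topology.

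A product probability measure $\PP=\bigotimes_{n\ge0}\PP_n$ on $\R\times\R_{>0}^\N$ is called {\em admissible} if there are $0<\sigma\le1$ and $\mathtt a,\mathtt b>0$ such that
\begin{equation}\label{adm}
\sup_{n\ge1}\xi_ne^{3\mathtt an^\sigma}<\infty\ \text{ almost surely},\qquad
\PP_n\text{ has a density bounded by }\mathtt b\,e^{\mathtt bn^\sigma}.
\end{equation}
For example, let $\xi_0$ have a bounded density and let $\xi_n$ be uniform on $[Re^{-n^\sigma},2Re^{-n^\sigma}]$, with any $R>0$. One may also take for the Birkhoff coordinates $z_n$, $n\ge1$, independent complex Gaussians of variance $Re^{-n^\sigma}$.

\begin{theorem}\label{main}
Let $f$ be real analytic, $\PP$ admissible, and $\vartheta>0$. There is $\e_0>0$ such that for every $|\e|\le\e_0$ there is a Borel set $\G_\e$ with $\PP(\G_\e)\ge1-\vartheta$ and, for every $\xi\in\G_\e$, a map $U:\T^\N\to C^\infty(\T,\R)$ and a sequence $\omega\in\R^\N$ with the following properties.
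\begin{description}
\item[(T1)] For each $s\ge0$, $U$ is a topological embedding into $H^s$. For each $\theta$, the curve $t\mapsto U(\theta+t\omega)$ is a smooth global solution of \eqref{pde}, of Gevrey class $1/\sigma$ in $x$. The frequencies $\omega_n$, $n\ge1$, are rationally independent.
\item[(T2)] With constants independent of $\e$ and $\xi$,
\[
\sup_\theta\|U(\theta)-U^{kdv}_\xi(\theta)\|_s\le C_s|\e|^{1/8},\qquad|\omega_n-\omega_n^{kdv}(\xi)|\le Cn|\e|^{1/8}.
\]
\item[(T3)] The torus has mean $[U]=\xi_0$ and actions
\[
\frac12\int_{\T^\N}\W(\pa_{\theta_n}U,U-\xi_0)\,d\theta=\xi_n,\qquad n\ge1,
\]
where $d\theta$ is the normalized Haar measure.
\item[(T4)] The torus is Lagrangian: for each $\theta$, the closed span in $H^0_0$ of the vectors $\pa_{\theta_n}U(\theta)$, $n\ge1$, equals its own $\W$-orthogonal.
\end{description}
\end{theorem}

\noindent
{\em Applications:} By (T1), the solutions on these tori are almost periodic in time and not quasi-periodic. For $\sigma=1$ they are analytic in $x$. The theorem also applies to the equations $u_t=-u_{xxx}+6uu_x+\pa_x(u^p)$, $p\in\Z_{\ge3}$, on a circle of large length $2\pi L$. Indeed, the substitution $u=L^{-2}v(t/L^3,x/L)$ leads to \eqref{pde} with $\e=L^{4-2p}$.

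\medskip\noindent
{\em Outline of the construction:} We construct approximately invariant manifolds of growing finite dimension. Opening modes successively is an idea of P\"oschel \cite{P}. We do not complete a KAM iteration between two openings, however. A manifold $V$ is enlarged to $V+\sum z_n\Phi_n$, where the $\Phi_n$ are approximate Floquet solutions, and then a single normal form step is made. The enlargement is modelled on the partially linearized Birkhoff map $\Psi_L$ of Kappeler and Montalto \cite{KM}, which goes back to Kuksin \cite{K2}, and on their expansion of Floquet solutions in powers of $1/n$. Each mode is opened on a disc of polynomially small radius, long before its actual amplitude matters. The derivative in the nonlinearity is absorbed by a translation depending on the angles, as in \cite{BBM}. The drift of the actions is removed by the usual exactness argument (cf.\ \cite{LGJV,BB}).

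The main difficulty, pointed out by Bourgain \cite{B}, is that rapidly decaying actions hardly modulate the frequencies. We use two mechanisms. A divisor $k\cdot\omega$ involving only a few high modes is moved by the low actions, through the coefficients of the expansion $\omega_n\sim n^3+\gamma_0n+\gamma_2n^{-3}+\cdots$. The other divisors involve modes whose own actions are large on the scale of the current step. For them we need the twist matrix $\pa\omega_n/\pa I_m$, which is an unbounded perturbation of that of KdV. Theorem \ref{twist} describes it. Its diagonal may degenerate at one site, and we deal with that site by second derivatives, in the spirit of R\"ussmann \cite{R}.

\medskip\noindent
{\em Comments:} The persistence of finite gap tori of \eqref{pde} is due to Kuksin \cite{K1,K2}; see also \cite{KP} and the survey \cite{HK}. With the coordinates of \cite{KM} it was extended to quasi-linear perturbations in \cite{BKM}. For stability near finite gap tori over long finite times see \cite{KM2,H1}.

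Full dimensional tori with stretched exponential decay were constructed by Bourgain \cite{B} for NLS with a random convolution potential, and sets of them of asymptotically full measure in \cite{BCGP}. Without external parameters, Bernier, Gr\'ebert and Robert \cite{BGR} found infinite dimensional tori with sparse support for NLS, and Bernier and Procesi \cite{BP} found Lagrangian ones. Their analysis of the amplitude to frequency map is the closest precedent of Theorem \ref{twist}. For nonlinearities containing a derivative, Wu and Yuan \cite{WY} obtained sparse tori for a perturbed mKdV equation; see also \cite{H2} for generalized Benjamin-Ono equations. The tori in \cite{BGR,BP,WY} are small, and the decay of their actions is dictated by the iteration. To our knowledge, Theorem \ref{main} is the first result on infinite dimensional tori of arbitrary size for a perturbed integrable PDE, and the first on full dimensional tori for an unbounded perturbation without external parameters.

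Three limitations should be noted. We do not treat densities depending on $u_x$. The mean of the initial datum is one of the random variables. Finally, ``most'' refers to a measure on the set of unperturbed tori; we do not estimate the measure of the union of the perturbed tori in phase space.

\medskip\noindent
{\em Organization:} The iteration is set up in Section \ref{sec2} and carried out in Section \ref{sec3}. Section \ref{sec4} treats the frequencies, Section \ref{sec5} the excluded parameters, and Section \ref{sec6} the limit. Appendix \ref{appA} lists the results on KdV that we quote. Appendix \ref{appB} constructs approximate Floquet solutions, and Appendix \ref{appC} proves a nondegeneracy property of the KdV frequencies.

\section{Approximately invariant manifolds}\label{sec2}

Fix $f$, $\PP$, $\vartheta$, and assume $\e\ne0$. For $\mathtt R$ large, the set
\[
\Q=\{\xi:\ |\xi_0|\le\mathtt R,\ \ 0\le n\xi_n\le\mathtt R^2e^{-2\mathtt an^\sigma}\ \ \forall n\ge1\}
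\]
has probability greater than $1-\vartheta/3$. It is compact in the product topology. By Lemma \ref{nondeg} there is a compact set $\Q_0\subset\Q$ with $\PP(\Q_0)>1-\vartheta/2$, whose points are nondegenerate in the sense of that lemma and have $\xi_n>0$ for all $n\ge1$.

\medskip\noindent
{\bf Parameters.} Let $\kappa>0$ be a small absolute constant, and let $\alpha<\mathtt a/2$ be given by Lemma \ref{lemA}. Put
\[
\kappa'=10^{-5}\kappa^2\min(1,\alpha/\mathtt b),\qquad r=\lceil4/\kappa'\rceil .
\]
Fix an even integer $M\ge100r/\kappa^2$, put $A=4M$, and then fix a sufficiently small $\eta_0>0$. For $j\ge0$ let
\begin{gather*}
\eta_j=\eta_0^{(1.02)^j},\qquad\ell_j=\log(1/\eta_j),\qquad N_j=\eta_j^{-1/M},\qquad\delta_j=\eta_j^\kappa,\qquad h_j=\delta_j^{40},\\
\lambda_j=\kappa'\ell_j,\qquad d_j=(10^5\lambda_j/\alpha)^{1/\sigma},\qquad
w^j_n=\begin{cases}\alpha n^\sigma/\log^2\ell_j,&n\le d_j,\\ \lambda_j,&n>d_j.\end{cases}
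\end{gather*}
The modes $|n|\le N_j$ will be open at stage $j$. The actions $I_m$, $m\le d_j$, will serve to move the divisors. Since $\ell_j$ grows geometrically,
\[
\alpha_n^j:=\alpha n^\sigma-100\sum_{i<j}w_n^i>\frac\alpha2n^\sigma,\qquad w_n^j\le\min\Big(\lambda_j,\frac{\alpha n^\sigma}{100}\Big).
\]
The definitions also give
\begin{equation}\label{par}
h_{j+1}\le h_je^{-100\lambda_j},\qquad N_{j+1}\le e^{\lambda_j/2},\qquad N_{j+1}^{3r+4}\le\delta_j^{-\kappa},\qquad e^{\mathtt bd_j^\sigma}\le\delta_j^{-\kappa}.
\end{equation}
The divisors of step $j$ are indexed by
\[
\K_j=\Big\{0\ne k\in\Z^\N:\ k_n=0\text{ for }n>N_{j+1},\ \ |k|_j:=\sum_nw_n^j|k_n|\le4\ell_j\Big\}.
\]
Each $k\in\K_j$ satisfies $\sum_{n>d_j}|k_n|\le r$ and $\sum_n|k_n|\le N_j$.

Two further indices occur. Parameters are excluded from a large step $j_0$ on. The perturbation is first corrected at the step $j_*$, defined as the largest $j$ with $|\e|\le\eta_j^5$. We take $\e_0$ so small that $j_*$ is large in terms of $j_0$. Constants $C$ do not depend on $j$, $j_0$, $\e$ or $\xi$. The notation $O(\eta^{t-})$ stands for a bound $C\eta^{t-C_0\kappa}$ with an {\em absolute} constant $C_0$. Finitely many $C_0$ occur, and $\kappa$ is chosen so that $C_0\kappa<10^{-3}$ for all of them.

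\medskip\noindent
{\bf Domains.} To keep track of translations we embed \eqref{pde} in the family
\[
u_t=X_y(u):=\pa_x\big(-u_{xx}+F_y'(x,u)\big),\qquad F_y(x,u)=u^3+\e f(x+y,u),
\]
where primes denote derivatives in $u$. Then $\tau_sX_y(u)=X_{y+s}(\tau_su)$.

For $0\le t\le100$ put $h=h_je^{-t\lambda_j}$ and $\alpha_n=\alpha_n^j-tw_n^j$. Let $D_j^t(\xi)$ be the set of complex points $(c,y,z)$, $z=(z_n)_{n\ne0}$, with
\[
|c-\xi_0|<h,\quad|{\rm Im}\,y|<\alpha_1,\quad|z_nz_{-n}-n\xi_n|<h,\quad|z_{\pm n}|<R_n:=e^{\alpha_n}\sqrt{n\xi_n}+hn^{-A}
\]
for all $n\ge1$; here $y$ is taken modulo $2\pi$. We have $D_{j+1}^0(\xi)\subset D_j^{100}(\xi)$ and $hn^{-A}\le R_n\le Cn^{-A}$. A point is {\em real} if $c,y\in\R$ and $z_{-n}=\bar z_n$.

The torus $\T^\N$ acts by the rotations $z_n\mapsto e^{\ii\theta_n}z_n$, where $\theta_{-n}=-\theta_n$. We write $\pa_n=\pa/\pa z_n$ and $\pa_{\theta_n}=\ii(z_n\pa_n-z_{-n}\pa_{-n})$. The average over rotations is $\av{\cdot}$, and $g^{(k)}$ is the Fourier component of $g$ which rotations multiply by $e^{\ii k\cdot\theta}$. A map $g$ with values in $H^0$ is {\em equivariant} if
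\[
g\big(c,y+s,(e^{\ii ns}z_n)_n\big)=\tau_sg(c,y,z),\qquad s\in\R .
\]
Scalars are viewed here as constant functions of $x$.

\begin{lemma}\label{cauchy}
Let $N'\in\{N_j,N_{j+1}\}$ and $\eta=\eta_j$. Let $g$ be a holomorphic map on $D_j^t(\xi)$ with values in a Banach space, bounded by $1$ and independent of $z_n$ for $|n|>N'$. On $D_j^{t+1}(\xi)$ the following holds.

\noindent
(i) The polydisc in $z$ with radii $C^{-1}h_{j+1}|n|^{-A}$ around any point lies in $D^t_j(\xi)$. Hence $\pa_ng=|n|^AO(\eta^{0-})=O(\eta^{-4.08-})$.

\noindent
(ii) $|g^{(k)}|\le e^{-|k|_j}$. Both $\sum_k|g^{(k)}|$ and $\pa_{\theta_n}g$ are $O(\eta^{0-})$, and $\sum_{|k|_j>4\ell_j}|g^{(k)}|=O(\eta^{2-})$. Moreover $\#\K_j\le C\delta_j^{-\kappa}$.

\noindent
(iii) If $g$ takes values in $H^p$ and is equivariant, then $\|\tau_sg\|_p\le1$ for $|{\rm Im}\,s|\le1/N'$. Hence $\|g\|_{p+q}\le C_q(N')^q$.

\noindent
(iv) If rotations multiply $g$ by $e^{\ii\theta_n}$, then $g=z_n\tilde g$ with $\tilde g$ holomorphic, rotation invariant, and $\tilde g=|n|^AO(\eta^{0-})$. If $g$ is rotation invariant and vanishes wherever $z_n=z_{-n}=0$, where $1\le n\le N'$, then $g/I_n=n^{2A}O(\eta^{0-})$.
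\end{lemma}

\begin{proof}
(i) From $t$ to $t+1$ the number $h$ drops by a factor of at least $2$, and $|z_n|\le C$.

(ii) Complex rotations with $|{\rm Im}\,\theta_n|\le w_n^j$ map $D_j^{t+1}$ into $D_j^t$. This bounds $g^{(k)}$ and $\pa_{\theta_n}g$. Comparison with an integral gives $\sum_n\log\coth(sn^\sigma)\le Cs^{-1/\sigma}$. Together with \eqref{par} this yields
\[
\sum_ke^{-|k|_j/2}\le\prod_{n\le N_{j+1}}\coth(w^j_n/4)=e^{o(\ell_j)},
\]
and the two sums are estimated. For $k\in\K_j$ there are at most $(2N_{j+1}+1)^r$ choices of $(k_n)_{n>d_j}$. The number of choices of the other entries is at most $e^{4\ell_j/\log\ell_j}\prod_{n\le d_j}\coth\big(w_n^j/(2\log\ell_j)\big)=e^{o(\ell_j)}$.

(iii) Since $n/N'\le w_n^j$ for $n\le N'$, equivariance extends to complex $s$.

(iv) The domain is a Reinhardt domain in $z$, so the factorizations are read off from the Laurent series. For given $I_n$ we may take $|z_n|$ close to $R_{|n|}$, which bounds $\tilde g$. Around each value of $I_n$ on $D^{t+1}_j$, a disc of radius $\varrho=C^{-1}h_{j+1}^2n^{-2A-1}$ consists of values of $I_n$ on $D_j^t$. If $|I_n|\ge\varrho/2$ we divide directly. Otherwise we use $g|_{I_n=0}=0$ and Cauchy's estimate.
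\end{proof}

A scalar function which is rotation invariant and equivariant does not depend on $y$. It is a holomorphic function of $I$ on a set containing the polydisc
\begin{equation}\label{poly}
|I_0-\xi_0|<h,\qquad|I_m-\xi_m|<h^2m^{-2A-1},\quad m\ge1 .
\end{equation}

\noindent
{\bf Stages.} Let $g_l(y,u)$, $0\le l\le M/2$, be the functionals of Lemma \ref{formal}. A {\em stage} of index $j$ consists of
\begin{itemize}
\item a map $V$ with values in $H^{3M}$ and $[V]=c$,
\item scalar functions $\beta_l$, $0\le l\le M/2$, with $\beta_1=0$,
\item rotation invariant functions $\omega_n$, $1\le n\le N_j$.
\end{itemize}
All are holomorphic, equivariant, real at real points, and independent of $z_n$ for $|n|>N_j$. We put $\omega_{-n}=-\omega_n$ and
\begin{equation}\label{tail}
\gamma_l=\av{g_l(y-\beta_0,V)},\qquad\omega_n=n^3+\sum_l\gamma_ln^{1-2l}\quad(n>N_j),\qquad Z=\sum_{n\ge1}\omega_n\pa_{\theta_n}.
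\end{equation}

At real points the approximately invariant manifold is $U=\tau_{\beta_0}V$. For a vector field $Y$ in the variables $z$ let $\nabla_Y=Y+(Y\beta_0)\pa_x$, so that $YU=\tau_{\beta_0}\nabla_YV$. We abbreviate $\nabla_n=\nabla_{\pa_n}$ and $\nabla_{\theta_n}=\nabla_{\pa_{\theta_n}}$. Identities for $U$ at real points give identities for $V$, which extend to complex points by analyticity. The errors and the action integrals of the stage are
\[
E=\nabla_ZV-X_{y-\beta_0}(V),\qquad E_l=Z\beta_l-g_l(y-\beta_0,V)+\gamma_l,\qquad J_n=\tfrac12\av{\W(\nabla_{\theta_n}V,V-c)}.
\]
If $U$ depends on a parameter $t$, integration by parts in $\theta_n$ gives the first formula below. The second is a special case, for $Y$ commuting with rotations:
\begin{equation}\label{var}
\pa_tJ_n=\av{\W(\pa_{\theta_n}U,\pa_tU)},\qquad YJ_n=\av{\W(\nabla_{\theta_n}V,\nabla_YV)}.
\end{equation}
Finally, $\M:h^0_0\to H^0_0$ is the operator with columns $\nabla_nV$ for $|n|\le N_j$ and $e_n$ for $|n|>N_j$. Spaces are complexified whenever needed.

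\begin{proposition}\label{iter}
Let $j_0$ be large and $j_*$ be large in terms of $j_0$. There are compact sets $\G_j$ and stages $(V^j,\beta^j,\omega^j)$ on $\bigcup_{\xi\in\G_j}D_j^0(\xi)$, $j\ge0$, such that
\[
\G_j=\Q_0\quad(j\le j_0),\qquad\G_{j+1}=\{\xi\in\G_j:\ |k\cdot\omega^j(\xi)|\ge\delta_j\ \ \forall k\in\K_j\}\quad(j\ge j_0),
\]
and the following holds.
\begin{description}
\item[(S1)] For $j\le j_*$ we have $V^j=c+\Psi(\pi_jz)$, $\beta_0^j=0$, and $\omega_n^j=\omega_n^{kdv}(c,I(\pi_jz))$ for $n\le N_j$. Here $\pi_j$ is the truncation to $|n|\le N_j$.
\item[(S2)] $J^j_n=I_n$ for $n\le N_j$, and $\|E^j\|_0\le\eta_j^{4.8}$. For $j>j_0$ also $|E_l^j|\le\eta_j$.
\item[(S3)] The quantities $\|V^{j+1}-V^j\|_{3M}$, $|\gamma_l^{j+1}-\gamma_l^j|$ and $|\beta_l^{j+1}-\beta_l^j|$ are at most $\eta_j^{0.7}$, except that $\beta_l^{j_0+1}-\beta_l^{j_0}=O(\eta_{j_0}^{0-})$ for $l\ge2$. Moreover
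\[
|\omega_n^{j+1}-\omega_n^j|\le\min(n\eta_j^{0.7},n^A\eta_j^{4.7})\quad(n\ge1),\qquad\|\M^{j+1}-\M^j\|\le N_j^{-1/3}.
\]
\end{description}
\end{proposition}

The proof is given in Section \ref{sec3}. Here we record what follows once the stages up to index $j$ have been constructed. Summing (S3) and using Lemma \ref{lemA}, we get
\begin{equation}\label{unif}
\|V^j\|_{3M}+|\beta_0^j|+\|(\M^j)^{\pm1}\|\le C,\qquad|\omega^j_n-n^3|\le Cn,\qquad\|\nabla_nV^j-e_n\|_0\le\frac C{|n|}+\frac1{10},
\end{equation}
the last for $|n|\le N_j$. The arguments of $f$ stay in a fixed compact subset of its domain of holomorphy. Applying Lemma \ref{cauchy}(i) to each increment, we find for $j\ge j_*$, on $D^1_j(\xi)$,
\begin{equation}\label{der}
|\beta_l^j|\le N_j,\qquad|\pa_m\beta_l^j|\le\eta_j^{-3.4},\qquad|z_n\pa_m\omega_n^j|\le C.
\end{equation}
Similarly, by \eqref{poly}, for $\xi\in\G_j$, $i\le j$, $m\ge0$ and $0\le\nu\le2$,
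\begin{equation}\label{tele}
n^{-1}|\pa_{I_m}^\nu(\omega_n^j-\omega_n^i)(\xi)|+|\pa_{I_m}^\nu(\gamma_l^j-\gamma_l^i)(\xi)|\le C(m+1)^{9M\nu}\eta_i^{0.6}.
\end{equation}

\begin{lemma}\label{div}
If $j\ge j_0$, $\xi\in\G_{j+1}$ and $k\in\K_j$, then $|k\cdot\omega^j|\ge\delta_j/2$ on $D_j^0(\xi)$.
\end{lemma}

\begin{proof}
Let $i$ be the first index with $\eta_i\le\delta_j^4$, so that $\eta_i\ge\delta_j^{4.08}$. By (S3), $|\omega_n^j-\omega_n^i|\le Cn\delta_j^{2.8}$. The function $\omega_n^i-n^3$ is bounded by $Cn$ on a polydisc around $\xi$ whose radii, in the variables on which it depends, are at least $\eta_i^9\ge\delta_j^{37}$. On $D_j^0(\xi)$ we have $|I_m-\xi_m|<\delta_j^{40}$. By Schwarz' lemma, $|\omega_n^i-\omega_n^i(\xi)|\le Cn\delta_j^3$ there. So $k\cdot\omega^j$ varies by at most $CN_{j+1}^2\delta_j^{2.8}\le\delta_j/2$.
\end{proof}

\section{The iteration step}\label{sec3}

In this section we prove Proposition \ref{iter}. We drop the index $j$ and write $+$ for $j+1$. Each use of Lemma \ref{cauchy} raises $t$ by one, and fewer than $100$ uses are needed. None of the operations depends on the centre $\xi\in\G_+$, so the results agree where the domains overlap. All operations preserve reality and equivariance. We first treat $j\ge j_*$.

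\medskip\noindent
{\em Step 1: Opening new modes.} Let $\varphi_n$ be the approximate Floquet solutions of Lemma \ref{wkb}, with $K=M$. For $|n|>N$ put
\[
\Phi_n=q_n\,\varphi_n(y-\beta_0,V),\qquad q_n=\exp\Big(\ii\sum_{l\ge2}\beta_ln^{1-2l}\Big)=1+O(n^{-2}).
\]
Then $\|\Phi_n-e_n\|_0\le C/|n|$. Since $e_{-n}\Phi_n$ is equivariant, $\|\Phi_n\|_{3M}\le C|n|^{3M}$. At real points,
\[
\tau_{\beta_0}\Phi_n=\exp\Big(\ii\sum_{l\ge0}\beta_ln^{1-2l}\Big)\varphi_n(y,U).
\]
Hence, for any vector field $Y$,
\begin{equation}\label{dPhi}
\nabla_Y\Phi_n=q_n\,d\varphi_n[\nabla_YV]+\ii\sum_{l\ge0}n^{1-2l}(Y\beta_l)\,\Phi_n .
\end{equation}
Take $Y=Z$. Since $\|E\|_{2M+1}\le CN^{2M+1}\eta^{4.8}$ and $|E_l|\le\eta$, Lemma \ref{wkb} gives
\begin{equation}\label{floq}
\|\nabla_Z\Phi_n+\ii\omega_n\Phi_n-dX_{y-\beta_0}(V)\Phi_n\|_0=O(\eta^{1-}),\qquad N<|n|\le N_+.
\end{equation}

Keep $\beta$ unchanged and define
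\[
V^\sharp=V+\sum_{N<|n|\le N_+}z_n\Phi_n .
\]
The new variables satisfy $|z_n|\le C|n|^{-A}\le C\eta^4$. Thus $\|V^\sharp-V\|_{3M}=O(\eta^{1-})$ and $\|V^\sharp-V\|_1=O(\eta^{4-})$. By \eqref{floq} and Taylor's formula,
\begin{equation}\label{Esharp}
\nabla_ZV^\sharp-X_{y-\beta_0}(V^\sharp)=E+O(\eta^{5-})\quad\text{in }H^0 .
\end{equation}
By \eqref{dPhi} and \eqref{der}, $\|\nabla_mV^\sharp-\nabla_mV\|_0=O(\eta^{0.6-})$ for $|m|\le N$. For the new modes, $\nabla_mV^\sharp=\Phi_m$.

We claim that the action integrals of $V^\sharp$ satisfy
\begin{equation}\label{Jsharp}
J_n^\sharp-I_n=n^{-A}O(\eta^{5-}),\qquad n\le N_+ .
\end{equation}
For $n>N$, Lemma \ref{wkb} gives $J_n^\sharp=\ii nI_n\av{\W(\Phi_n,\Phi_{-n})}=I_n(1+O(\eta^{1-}))$, which suffices. For $n\le N$,
\[
J_n^\sharp-I_n=\frac12\sum_{N<|m|\le N_+}z_mz_{-m}\av{\W(\nabla_{\theta_n}\Phi_m,\Phi_{-m})}.
\]
Insert \eqref{dPhi} in the average. Its first term contributes at most $C\|\nabla_{\theta_n}V\|_{2M+1}=n^{-A}O(\eta^{-2-})$. For the second term, note that $\av{\pa_{\theta_n}\beta_l}=0$ and that $\W(\Phi_m,\Phi_{-m})$ is constant up to $O(\eta^{1-})$. So it contributes $n^{-A}O(\eta^{-2.4-})$. Since $|z_mz_{-m}|\le C\eta^8$, \eqref{Jsharp} follows.

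\medskip\noindent
{\em Step 2: The error as a vector field.} Replace the columns $e_n$, $|n|>N$, of $\M$ by $\Phi_n$. The resulting operator $\widetilde\M$ differs from $\M$ by $O(N^{-1/2})$ in the Hilbert-Schmidt norm. Hence $P=\widetilde\M^{-1}E$ is $O(\eta^{4.8})$ in $h^0_0$. Translations multiply the component $P_n$ by $e^{\ii ns}$. Taking $s=\pm\ii/N$ gives $|P_n|\le Ce^{-|n|/N}$. As $N_+/N$ is a positive power of $1/\eta$, the components with $|n|>N_+$ have total size $O(\eta^5)$. We discard them and view $P$ as a vector field in the variables $z_n$, $|n|\le N_+$. By Step 1,
\begin{equation}\label{conj}
X_{y-\beta_0}(V^\sharp)=\nabla_{Z-P}V^\sharp+O(\eta^{5-}).
\end{equation}
From now on vector fields have only the components $|n|\le N_+$. Their $\ell^2$ and $\ell^\infty$ norms agree up to a factor $O(\eta^{0-})$.

\medskip\noindent
{\em Step 3: Averaging.} Write $P=\sum_kP^{[k]}$, where rotations multiply $P^{[k]}_n$ by $e^{\ii(k\cdot\theta+\theta_n)}$. The bounds of Lemma \ref{cauchy}(ii) apply to this decomposition, with an extra factor $e^{\lambda}=O(\eta^{0-})$. For a vector field $Y$ of the same type as $P^{[k]}$,
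\[
dY\,Z-dZ\,Y=(\ii k\cdot\omega-\mathcal N)Y,\qquad(\mathcal NY)_n:=\ii z_n\,d\omega_n[Y].
\]
The operator $\mathcal N$ preserves the type, and it is $O(\eta^{0-})$ by \eqref{der}. Since $\mathcal NY$ is tangent to the orbits of the rotations, $\mathcal N^2=0$. Put
\[
Y=-\sum_{k\in\K}\Big(\frac1{\ii k\cdot\omega}+\frac{\mathcal N}{(\ii k\cdot\omega)^2}\Big)P^{[k]},\qquad\Gamma_1={\rm id}+Y,\qquad Z_1=Z-P^{[0]}.
\]
Then $dY\,Z-dZ\,Y=-\sum_{k\in\K}P^{[k]}$, and $Y=O(\eta^{4.8-})$ by Lemma \ref{div}. This is much smaller than the radii in Lemma \ref{cauchy}(i), so we may compose with $\Gamma_1$. We have $dZ=O(\eta^{0-})$, and each further derivative costs $O(\eta^{-4.08-})$. The omitted part of $P$ is $O(\eta^{6.8-})$. Therefore
\[
(Z-P)\circ\Gamma_1-d\Gamma_1\,Z_1=O(\eta^{9.6-4.08-})=O(\eta^{5.5}).
\]
So \eqref{conj} holds for $(V^\sharp,\beta)\circ\Gamma_1$, with $Z_1$ in place of $Z-P$.

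Let $J^\flat_n$ be the action integrals of $(V^\sharp,\beta)\circ\Gamma_1$. Apply \eqref{var} to the family $(V^\sharp,\beta)\circ({\rm id}+tY)$, $0\le t\le1$. Its covariant derivative in $\theta_n$ is $O(n^{-A})$, and the one in $t$ is $O(\eta^{4.8-})$. With \eqref{Jsharp} we get $J^\flat_n-I_n=n^{-A}O(\eta^{4.8-})$.

\medskip\noindent
{\em Step 4: Restoring the actions.} By definition, $J^\flat_n$ vanishes where $z_n=z_{-n}=0$. Lemma \ref{cauchy}(iv) gives $J_n^\flat/I_n=1+n^AO(\eta^{4.8-})$. Hence the map $z_{\pm n}\mapsto(J_n^\flat/I_n)^{1/2}z_{\pm n}$ is ${\rm id}+O(\eta^{4.8-})$. By the contraction principle it has an inverse $\Gamma_2={\rm id}+O(\eta^{4.8-})$, which commutes with rotations. The action integrals of
\[
(V',\beta')=(V^\sharp,\beta)\circ\Gamma_1\circ\Gamma_2
\]
are $J_n^\flat\circ\Gamma_2=I_n$. With $Z_2=\Gamma_2^*Z_1$, and $\nabla$ now defined by $\beta_0'$, we have
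\begin{equation}\label{conj2}
X_{y-\beta_0'}(V')=\nabla_{Z_2}V'+O(\eta^{5-}).
\end{equation}
The field $Z_2$ commutes with rotations. Since $\Gamma_2^*\pa_{\theta_n}=\pa_{\theta_n}$, \eqref{der} shows that $Z_2-Z=O(\eta^{4.8-})$. By Lemma \ref{cauchy}(iv), its components are
\[
(Z_2)_{\pm n}=(\pm\ii\omega_n^++\varrho_n)z_{\pm n},\qquad\omega_n^+-\omega_n=n^AO(\eta^{4.8-}),
\]
where $\omega_n^+$ and $\varrho_n$ are functions of $I$. This defines the new frequencies for $n\le N_+$.

The drift $\varrho_n$ is negligible because the equation is Hamiltonian. Indeed, $\W(\pa_{\theta_n}U',X_y(U'))$ is a derivative in $\theta_n$, so its average vanishes. Pair \eqref{conj2} with $\nabla_{\theta_n}V'$ and use \eqref{var}. This gives
\[
2\varrho_nI_n=Z_2I_n=n^{-A}O(\eta^{5-}).
\]
By Lemma \ref{cauchy}(iv), $\varrho_nz_{\pm n}=O(\eta^{5-})$. Thus \eqref{conj2} holds with $Z^+=\sum\omega_n^+\pa_{\theta_n}$ in place of $Z_2$. Note also that
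\begin{equation}\label{div+}
|k\cdot\omega^+|\ge\delta/3,\qquad k\in\K .
\end{equation}

\noindent
{\em Step 5: Correcting the phases.} By Lemma \ref{cauchy}(i), the quantities $\|V'-V\|_{3M}$, $\beta'_l-\beta_l$ and $d(\Gamma_1\circ\Gamma_2)-{\rm Id}$ are $O(\eta^{0.72-})$. So is $\omega_n^+-\omega_n$ for $n\le N_+$. With $\gamma_l^+=\av{g_l(y-\beta_0',V')}$, it follows that $\gamma_l^+-\gamma_l$ and
\[
E_l'=Z^+\beta_l'-g_l(y-\beta_0',V')+\gamma_l^+
\]
are $O(\eta^{0.72-})$. Moreover $\av{E_l'}=0$. Define
\begin{equation}\label{phase}
\hat\beta_l=-\sum_{k\in\K}\frac{(E_l')^{(k)}}{\ii k\cdot\omega^+}=O(\eta^{0.72-}),\qquad\beta_l^+=\beta_l'+\hat\beta_l,\qquad V^+=\tau_{-\hat\beta_0}V' .
\end{equation}
The complex translation is allowed by Lemma \ref{cauchy}(iii). It changes $V'$ in $H^{3M}$, and the columns $\nabla_nV'$ in $H^0$, by $O(\eta^{0.72-})$. It does not change $U'=\tau_{\beta_0'}V'$. Hence it preserves the action integrals and the values of the $g_l$, and it only translates the error in \eqref{conj2}. Therefore
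\[
J_n^+=I_n,\qquad\|E^+\|_0=O(\eta^{5-}),\qquad E_l^+=\sum_{|k|_j>4\ell_j}(E_l')^{(k)}=O(\eta^{2}).
\]
Since $\eta_+^{4.8}=\eta^{4.896}$, this proves (S2). The estimates above also prove (S3). For $n>N_+$ use $\omega^+_n-\omega_n=nO(\eta^{0.72-})$ and $N_+^A=\eta^{-4.08}$. For the frame use $\|\M^+-\M\|\le CN^{-1/2}+O(\eta^{0.6-})$.

\medskip\noindent
{\em The steps $j<j_*$.} Here $V^j$, $\beta_0^j$ and $\omega^j$ are given by (S1). We have $J_n=I_n$ because $\Psi$ is symplectic. The errors $E$ and $E_0$ are $O(\e)=O(\eta_j^5)$. By Lemma \ref{lemA}, the increments of $V$ and $\gamma_l$ are $O(\eta^{1-})$, and that of $\M$ is $O(N^{-1/2})$. The increment of $\omega_n$ is $O(\eta^{8-})$ for $n\le N$, by (B4). It is $nO(\eta^{1-})$ for $n>N$, by Lemma \ref{rot} and \eqref{tail}. These bounds imply the corresponding ones in (S2) and (S3) if $\eta_0$ is small.

For $l\ge2$ put $\beta_l^j=0$ when $j\le j_0$. For $j\ge j_0$ define $\beta_l^{j+1}$ by \eqref{phase}, with $V'=V^{j+1}$ and $\beta'=\beta^j$. At $j=j_0$ the error $E_l'$ is $O(1)$, and afterwards it is $O(\eta^{1-})$. In both cases $E_l^+=O(\eta^{2-})$, and the increments of $\beta_l$ are as stated in (S3). This completes the proof of Proposition \ref{iter}. \hfill$\square$

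\section{Expansion of the frequencies and of the twist}\label{sec4}

Fix $j\ge j_0$ and $\xi\in\G_j$. Unless stated otherwise, quantities refer to stage $j$ and are evaluated at $I=\xi$. Recall from Lemma \ref{formal} that $\gamma_1=0$.

\begin{lemma}\label{one}
For $n\ge1$, $m\ge0$ and $0\le\nu\le2$ we have $|\pa^\nu_{I_m}\gamma_l|\le C(m+1)^{9M\nu}$ and
\[
\Big|\pa^\nu_{I_m}\Big(\omega_n-n^3-\sum_l\gamma_ln^{1-2l}\Big)\Big|\le C(m+1)^{9M\nu}n^{-M/2}.
\]
\end{lemma}

\begin{proof}
The first bound, and the second for $n\le N_0$, follow from \eqref{tele} with $i=0$. For $n>N_j$ the left side vanishes. If $N_i<n\le N_{i+1}$ with $i<j$, it vanishes at stage $i$. We then apply \eqref{tele} and $\eta_i\le n^{-M/1.02}$.
\end{proof}

This lemma is of no use when $m$ is comparable to $n$. The next theorem covers that range. Put $T_{nm}=\pa_{I_m}\omega_n$.

\begin{theorem}\label{twist}
There are real numbers $t_0,t_2$ with $|t_0+6|+|t_2|\le C|\e|$ such that, for $1\le m\le d_j$ and all $n\ge1$,
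\[
|\pa_{I_m}\gamma_0|\le Cm,\qquad\big|T_{nm}-n\,\pa_{I_m}\gamma_0-\delta_{nm}(t_2m^2+t_0)\big|\le C\,\frac{m^{3/2}}{n^3}.
\]
\end{theorem}

We first note that $T$ is almost symmetric. The field $Y_m=\frac12(z_m\pa_m+z_{-m}\pa_{-m})$ acts on functions of $I$ as $I_m\pa_{I_m}$. By \eqref{var} and (S2), at any stage $i$ and for $y=0$,
\[
I_m\pa_{I_m}\av{H(U)}=\av{\W(X_0(U),Y_mU)}=\omega_mI_m-\av{\W(E,\nabla_{Y_m}V)}.
\]
Divide by $I_m$ with Lemma \ref{cauchy}(iv), and differentiate. This gives
\begin{equation}\label{sym}
|T^i_{nm}-T^i_{mn}|\le C(nm)^{9M}\eta_i^4,\qquad n,m\le N_i .
\end{equation}

\begin{lemma}\label{two}
There are a constant $\rho_0$ and numbers $t_0,t_2$ as in Theorem \ref{twist} with the following property. For $\rho_0\le\rho\le d_j$ there is a real polynomial $\Pi_\rho$ in two variables, of degree at most $C$, such that
\[
\frac{T_{nm}}{nm}=\Pi_\rho\Big(\frac1n,\frac1m\Big)+\delta_{nm}\Big(t_2+\frac{t_0}{m^2}\Big)+O\big(\max(n,m)^{-4}\big),\qquad\rho\le n,m\le\rho^{200}.
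\]
\end{lemma}

\begin{proof}
{\em Reduction to an earlier stage.} Let $i$ be the first index with $\eta:=\eta_i\le\rho^{-M^3}$. Then $i\le j$, $\eta\ge\rho^{-2M^3}$, $\rho^{200}\le N_i$, and $\rho^{M}=O(\eta^{0-})$. Let $\xi'$ be obtained from $\xi$ by replacing $\xi_l$ with $0$ for all $l\ge\rho$. The difference $\xi-\xi'$ is smaller than any power of $\eta$ as $\rho\to\infty$. So the torus $I=\xi'$ lies in $D_i^{100}(\xi)$, and so does its complexification $|{\rm Im}\,\theta_l|\le\alpha l^\sigma/2$. By \eqref{tele} and Cauchy's estimate,
\[
T_{nm}^j(\xi)=T^i_{nm}(\xi')+O(\eta^{1/2}).
\]
Errors $O(\eta^{1/2})$ are admissible in the lemma. We therefore work at stage $i$, on the real torus $I=\xi'$, $y=0$.

\smallskip\noindent
{\em Slowly varying functions.} For a function $g(\theta,x)$ on this torus, write $g\in\mathcal S(t)$ if $|D_1\cdots D_sg|\le C_st$ for all $s\ge0$. Here each $D$ is either $\pa_x$ or a constant field $\sum_{l<\rho}v_l\pa_{\theta_l}$ with $|v_l|\le l^3$. The field $Z$ is a bounded multiple of such a field.

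An equivariant map bounded by $t$ in $H^1$ belongs to $\mathcal S(t)$. Indeed, it has the form $v((\theta_l+lx)_l,x)$, where $v(\theta,y)$ is its value at $x=0$, and
\begin{equation}\label{decay}
|\hat v(k,k_0)|\le Ct\exp\Big(-\frac\alpha2\Big(|k_0|+\sum_ll^\sigma|k_l|\Big)\Big).
\end{equation}
This bound is summable against any power of $|k_0|+\sum l^3|k_l|$, uniformly in the number of angles.

Hence $V,\beta_0,U\in\mathcal S(1)$. The same holds for $a=F_0''(x,U)$, $b=F_0'''(x,U)$ and $b_1=F_0''''(x,U)$. The maps $e_{-n_1-\dots-n_s}\nabla_{n_1}\cdots\nabla_{n_s}V$ are equivariant too. So for $s\le3$ and $|n_1|,\dots,|n_s|\le\rho^{200}$, Lemma \ref{cauchy} gives
\[
\pa_{n_1}\cdots\pa_{n_s}U\in e^{\ii(n_1+\dots+n_s)(x+\beta_0)}\,\mathcal S(\eta^{0-}).
\]
The corresponding derivatives of $ZU-X_0(U)$ have the same form, with $\mathcal S(\eta^{4.8-})$. We write $\simeq$ for equality up to the appropriate exponential factor times an element of $\mathcal S(\eta^{1-})$.

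Let $L=dX_0(U)$, $\phi_n=\pa_nU$ and $\chi_{n,m}=\pa_n\pa_mU$, where $\rho\le|n|,|m|\le\rho^{200}$. Differentiating the invariance equation gives
\begin{equation}\label{lin}
(Z+\ii\omega_n-L)\phi_n\simeq0,\qquad(Z+\ii\omega_n+\ii\omega_m-L)\chi_{n,m}\simeq\pa_x(b\phi_n\phi_m)\quad(n+m\ne0).
\end{equation}

\noindent
{\em Expansion of $\phi_n$.} Let $\psi_n$ and $\Omega_n$ be the truncations of Appendix \ref{appB}, of order $K=4M^3$, evaluated at $U$. Put $\zeta=\ii n$ and $\phi_n=e^{\ii n(x+\beta_0)}v$. Then $(3\zeta^2\pa_x+B)v\simeq0$, where
\[
B=Z+\ii(\omega_n-n^3)+\zeta Z\beta_0+3\zeta\pa_x^2+\pa_x^3-(\zeta+\pa_x)\circ a
\]
maps $\mathcal S(t)$ into $\mathcal S(|n|t)$. Write $v=p\psi_n+\tilde v$ with $p=[v]/[\psi_n]$, so that $[\tilde v]=0$. By \eqref{psi},
\[
(3\zeta^2\pa_x+B)(p\psi_n)\simeq\tilde p\,\psi_n,\qquad\tilde p=Zp+(\ii\omega_n-\ii\Omega_n+\zeta Z\beta_0)p .
\]
Taking the mean in $x$ gives $\tilde p\simeq-[B\tilde v]/[\psi_n]$. Therefore
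\[
3\zeta^2\pa_x\tilde v\simeq-B\tilde v+\psi_n[B\tilde v]/[\psi_n].
\]
Each use of this identity improves the bound on $\tilde v$ by a factor $1/|n|$. After $K$ uses, $\tilde v\simeq0$ and $\tilde p\simeq0$. With $q_n=e^{\ii n\beta_0}p$ we obtain
\begin{equation}\label{phin}
\phi_n\simeq q_ne_n\psi_n,\qquad Zq_n\simeq\ii(\Omega_n-\omega_n)q_n,\qquad q_{-n}=\bar q_n .
\end{equation}
By \eqref{unif}, $|p-1|\le1/2$. So $q_n$ has a smooth logarithm on the torus.

Next let $\varpi=\ii n\W(\phi_n,\phi_{-n})$. By \eqref{phin} and \eqref{norm}, $\varpi\simeq|q_n|^2$. We claim that $\varpi\simeq1$. If $i\le j_*$, then $\varpi=1$ because $\Psi$ is symplectic. Let $i>j_*$. The identity $J_n=I_n$ gives $\av\varpi=1$, and \eqref{lin} gives $Z\varpi\simeq0$. By \eqref{div+}, the Fourier modes of $\varpi$ with $k\in\K_{i-1}$ contribute $\simeq0$. The other nonzero modes have $\frac\alpha4\sum l^\sigma|k_l|\ge25|k|_{i-1}>100\ell_{i-1}$, so they are negligible by \eqref{decay}. Thus
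\begin{equation}\label{qone}
|q_n|^2\simeq1 .
\end{equation}

\noindent
{\em Expansion of $\chi_{n,m}$.} Let $n+m\ne0$, and put $\zeta'=\ii m$, $s=\zeta+\zeta'$ and $\chi_{n,m}=q_nq_me_{n+m}v$. Then $v\in\mathcal S(\eta^{0-})$. By \eqref{lin} and \eqref{phin},
\[
\big(Z+\ii\Omega_n+\ii\Omega_m+(s+\pa_x)^3-(s+\pa_x)\circ a\big)v\simeq(s+\pa_x)(b\psi_n\psi_m).
\]
The leading term of the operator is $s^3-\zeta^3-\zeta'^3=3\zeta\zeta's$. Put $\mathsf x=1/\zeta$, $\mathsf y=1/\zeta'$ and $\mathsf w=1/(\zeta\zeta's)$. Then
\[
s^2\mathsf w=\mathsf x+\mathsf y,\qquad s\mathsf w=\mathsf{xy},\qquad(\mathsf x+\mathsf y)\mathsf w=\mathsf x^2\mathsf y^2,\qquad|\mathsf w|\le2\max(|n|,|m|)^{-2}.
\]
After multiplication by $\mathsf w$ the equation reads
\[
(3+B')v\simeq(\mathsf{xy}+\mathsf w\pa_x)(b\psi_n\psi_m).
\]
Here $B'$ is a polynomial in $(\mathsf x,\mathsf y,\mathsf w)$ without constant term, symmetric in $\mathsf x,\mathsf y$. Its coefficients are real differential operators preserving the classes $\mathcal S(t)$. We solve by $K$ terms of the Neumann series. With \eqref{qone} it follows that
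\[
\mathcal C(n,m):=\av{[b\,\phi_{-n}\phi_{-m}\chi_{n,m}]}
\]
is $\simeq$ a polynomial in $(\mathsf x,\mathsf y,\mathsf w)$ with bounded real coefficients. This polynomial is symmetric in $\mathsf x,\mathsf y$ and lies in the ideal generated by $\mathsf{xy}$ and $\mathsf w$. The coefficient of $\mathsf{xy}$ is $\frac13\av{[b^2]}$.

The three variables are purely imaginary, so taking the real part retains the monomials of even degree. The factor of $\mathsf w^1$ is then odd and symmetric, hence divisible by $\mathsf x+\mathsf y$. We conclude that
\begin{equation}\label{Cexp}
{\rm Re}\,\mathcal C(n,m)=-\frac{\av{[b^2]}}{3nm}+Q\Big(\frac1n,\frac1m\Big)+O\big(\max(|n|,|m|)^{-4}\big),
\end{equation}
where $Q$ is a polynomial with bounded coefficients and no terms of degree less than four.

\smallskip\noindent
{\em Formula for the twist.} Let $n,m>0$ and $Z_m=\sum_{l<\rho}T_{lm}\pa_{\theta_l}$. For $n\ne m$, apply $\pa_n\pa_m\pa_{-m}$ to the invariance equation:
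\begin{multline*}
(Z+\ii\omega_n-L)\pa_n\pa_m\pa_{-m}U+\frac1m(Z_m+\ii T_{nm})\phi_n\\
\simeq\pa_x\big(b_1\phi_n|\phi_m|^2+b(\phi_n\chi_{m,-m}+\phi_{-m}\chi_{n,m}+\phi_m\chi_{n,-m})\big).
\end{multline*}
For $n=m$ the same formula holds with $2/m$ in place of $1/m$. Now apply $\av{\W(\cdot,\phi_{-n})}$. The first term drops out by \eqref{lin}, since $Z-L$ is skew symmetric for this pairing. Put
\[
\mathcal A(n,m)=\av{[b|\phi_n|^2\chi_{m,-m}]}-\frac1m\av{\W(Z_m\phi_n,\phi_{-n})},\qquad\mathcal B(n,m)=\av{[b_1|\phi_n|^2|\phi_m|^2]}.
\]
We obtain
\begin{equation}\label{formula}
\begin{aligned}
\frac{T_{nm}}{nm}&\simeq\mathcal A(n,m)+\mathcal B(n,m)+\mathcal C(n,m)+\mathcal C(n,-m)\qquad(n\ne m),\\
\frac{T_{mm}}{m^2}&\simeq\mathcal A(m,m)+\tfrac12\mathcal B(m,m)+\tfrac12\mathcal C(m,m).
\end{aligned}
\end{equation}

By \eqref{phin} and \eqref{qone}, $\mathcal B$ is $\simeq$ a polynomial in $(1/n,1/m)$. For fixed $m$, $\mathcal A(n,m)$ is $\simeq$ a polynomial in $1/n$ of bounded degree. To see this, expand $(\zeta+\pa_x)^{-1}$ in powers of $1/\zeta$, and note that the term containing $Z_mq_n$ is $\simeq\av{Z_m\log q_n}/(\ii n)=0$.

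The real parts of $\mathcal B(n,m)$ and $\mathcal C(n,\pm m)$ are symmetric in $n,m$ by definition. So \eqref{sym} and \eqref{formula} give ${\rm Re}\,\mathcal A(n,m)\simeq{\rm Re}\,\mathcal A(m,n)$. Choose integer nodes in $[\rho,2\rho]$ at mutual distance at least $\rho/C$. The corresponding Lagrange basis polynomials in $1/n$ are bounded for $n\ge\rho$. Interpolating in $1/n$, and then by symmetry in $1/m$, we see that ${\rm Re}\,\mathcal A$ is $\simeq$ a polynomial in $(1/n,1/m)$.

Let $\Pi_\rho$ be the sum of the four polynomials obtained for the terms in the first line of \eqref{formula}. The lemma follows for $n\ne m$. On the diagonal, \eqref{Cexp} and \eqref{formula} give
\[
\frac{T_{mm}}{m^2}-\Pi_\rho\Big(\frac1m,\frac1m\Big)=-\frac12\av{[b_1|\psi_m|^4]}-\frac{\av{[b^2]}}{6m^2}+O(m^{-4}).
\]
Since $|\psi_m|^2=\psi_m\psi_{-m}$ is even in $m$, the right side is $t_2+t_0m^{-2}+O(m^{-4})$. The bounds on $t_0,t_2$ follow from $b=6+O(\e)$ and $b_1=O(\e)$. Both numbers are averages over the torus of fixed functionals of $U$ which are Lipschitz on bounded subsets of $H^{10}$. By (S3) we may compute them at stage $j$ and $I=\xi$, with an error $O(\eta^{1/2})$. Then they do not depend on $\rho$.
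\end{proof}

\begin{proof}[Proof of Theorem \ref{twist}]
Put $\mathsf e_m=m^{-1}\pa_{I_m}\gamma_0$ and $S_{nm}=T_{nm}/(nm)-\delta_{nm}(t_2+t_0m^{-2})$. We have to show that
\begin{equation}\label{goal}
|\mathsf e_m|\le C,\qquad|S_{nm}-\mathsf e_m|\le Cm^{1/2}n^{-4}.
\end{equation}
For $m\le\rho_0$ this follows from Lemma \ref{one}. We shall use the following consequence of Lagrange interpolation. If a polynomial of bounded degree is $O(t)$ at the points $1/n$, where $n$ runs through an interval of integers of size and length comparable to $\rho$, then its coefficient of degree $\nu$ is $O(t\rho^\nu)$.

Let $\rho=2^s\rho_0\le d_j$. The polynomials $\Pi_\rho$ and $\Pi_{2\rho}$ agree up to $O(\rho^{-4})$ for $n,m\in[2\rho,4\rho]$. So their coefficients of total degree $\nu$ differ by $O(\rho^{\nu-4})$. The coefficients of $\Pi_{\rho_0}$ are bounded. Summing over the dyadic scales, we find that the coefficients of $\Pi_\rho$ of degree $\nu$ are $O(1)$ for $\nu\le3$ and $O(\rho^{\nu-7/2})$ for $\nu\ge4$.

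Let $m\in[\rho,2\rho]$ and $\bar\rho=\rho^{200}$. By Lemma \ref{one} and $\gamma_1=0$,
\begin{equation}\label{far}
S_{nm}=\mathsf e_m+n^{-4}Q_m(1/n)+O(n^{-4}),\qquad n\ge\bar\rho/2,
\end{equation}
with a polynomial $Q_m$ of bounded degree. Compare this with Lemma \ref{two} for $n\in[\bar\rho/2,\bar\rho]$. For $\nu\le3$, the coefficient of degree $\nu$ of $\Pi_\rho(\cdot,1/m)-\mathsf e_m$ is then $O(\bar\rho^{\nu-4})$. In particular $|\mathsf e_m|\le C$. For $\rho\le n\le\bar\rho$ these four terms contribute $O(n^{-4})$. By the previous paragraph, the terms of higher degree in $1/n$ contribute $O(\rho^{1/2}n^{-4})$. This proves \eqref{goal} for $\rho\le n\le\bar\rho$. It follows that $Q_m(1/n)=O(\rho^{1/2})$ on $[\bar\rho/2,\bar\rho]$, and hence for all $n\ge\bar\rho$. By \eqref{far}, \eqref{goal} holds for all $n\ge\rho$.

It remains to treat $n<\rho$. By \eqref{sym} and what we have proved, $\mathsf e_m$ varies by $O(\rho^{-7/2})$ on each interval $[\rho,2\rho]$. So $|\mathsf e_n-\mathsf e_m|\le Cn^{-7/2}$ for $n<m$. Using \eqref{sym} again,
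\[
S_{nm}=\mathsf e_n+O(n^{1/2}m^{-4})=\mathsf e_m+O(n^{-7/2}),
\]
which implies \eqref{goal}.
\end{proof}

\section{Measure estimates}\label{sec5}

\begin{proposition}\label{trans}
Let $j_0$ be large and $j_*$ be large in terms of $j_0$. For any $j\ge j_0$, $\xi\in\G_j$ and $k\in\K_j$ there are $0\le m\le d_j$ and $0\le\nu\le2$ with
\[
|\pa^\nu_{I_m}(k\cdot\omega^j)(\xi)|\ge N_{j+1}^{-3r-4}.
\]
\end{proposition}

\begin{proof}
Otherwise there is a sequence of counterexamples with $j_0\to\infty$, and hence $\e\to0$. We pass to subsequences freely and write $d=d_j$, $N=N_{j+1}$. The points $\xi$ converge to some $\xi^*\in\Q_0$. By (S1) and \eqref{tele}, each $\pa^\nu_{I_m}\omega_n$ and each $\pa^\nu_{I_m}\gamma_l$ converges to its KdV value at $\xi^*$. Put
\[
p_s=\sum_nk_nn^s,\qquad\|k\|=|p_3|+|p_1|+\sum_n|k_n|n^{-3}\ge N^{-3}.
\]

If $t_2>0$, let $n_*$ be an integer closest to $(-t_0/t_2)^{1/2}$. Then $n_*\to\infty$, and $|t_2m^2+t_0|\ge\min(1,|m-n_*|/m)$. If $t_2\le0$, then $|t_2m^2+t_0|\ge1$ and we put $n_*=\infty$, $k_{n_*}=0$. Theorem \ref{twist}, applied to $\pa_{I_m}(k\cdot\omega)=O(N^{-3r-4})$, gives
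\begin{equation}\label{row}
|k_m|\le Cm^{3/2}\Big(1+\frac m{|m-n_*|}\Big)\|k\|,\qquad1\le m\le d,\quad m\ne n_* .
\end{equation}

\noindent
{\em Case 1: $\|k\|\le d^{-11/4}$.} The integers $p_1$ and $p_3$ vanish. By \eqref{row}, so do all $k_m$ with $m\le d$, $m\ne n_*$. Thus the support of $k$ has at most $r+1$ elements. Its smallest element $n_0$ satisfies $n_0\ge d^{11/12}$, and $\sum|k_n|\le r+d^{1/4}\le n_0$.

Consider the polynomial $Q(s)=\prod(s-n^{-2})$, the product being over the other elements $n$ of the support. It has degree at most $r$ and bounded coefficients, and
\[
\Big|\sum_nk_nn^{-3}Q(n^{-2})\Big|=|k_{n_0}|\,n_0^{-3}\,|Q(n_0^{-2})|\ge C^{-1}n_0^{-3r-3}.
\]
Hence $\max_{2\le l\le r+2}|p_{1-2l}|\ge C^{-1}n_0^{-3r-3}$. Let $L=2r+2$. By Lemma \ref{one},
\[
\pa^2_{I_m}(k\cdot\omega)=\sum_{l=2}^L(\pa^2_{I_m}\gamma_l)\,p_{1-2l}+O(n_0^{-4r-4}),\qquad1\le m<L .
\]
The matrix $(\pa^2_{I_m}\gamma_l)$ converges to an invertible one, by (N1) of Lemma \ref{nondeg}. So one of these derivatives has modulus at least $C^{-1}N^{-3r-3}$. This is a contradiction.

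\smallskip\noindent
{\em Case 2: $\|k\|>d^{-11/4}$.} Divide $k$ by $\|k\|$. Then $\sum_{n>d}|k_n|n^{-3}\le rd^{-1/4}\to0$. By \eqref{row} and H\"older's inequality, for any $m_0\ge1$,
\[
\sum_{m_0<m\le d,\ m\ne n_*}|k_m|m^{-3}\le Cm_0^{-1/6}.
\]
So mass can escape to infinity only through the site $n_*$. Let $p_3^*,p_1^*,k_n^*,\mu$ be the limits of $p_3,p_1,k_n,k_{n_*}n_*^{-3}$. Then
\begin{equation}\label{unit}
|p_3^*|+|p_1^*|+|\mu|+\sum_n|k_n^*|n^{-3}=1,\qquad|k_n^*|\le Cn^{3/2}.
\end{equation}
For fixed $m$ and $\nu$, Lemma \ref{one} gives $n^3\pa^\nu_{I_m}(\omega_n-n^3-\gamma_0n)=\pa^\nu_{I_m}\gamma_2+O(n^{-2})$. We may thus pass to the limit in $\pa^\nu_{I_m}(k\cdot\omega)\to0$. With the notation of Appendices \ref{appA} and \ref{appC} we find, at $\xi^*$,
\begin{equation}\label{limit}
\pa^\nu_{I_m}\big(p_3^*+6I_0p_1^*+\mu\gamma_2^{kdv}\big)+\sum_nk_n^*\,\pa^\nu_{I_m}\omega_n^\star=0,\qquad m\ge0,\quad0\le\nu\le2 .
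\end{equation}

The case $m=0$, $\nu=1$ gives $p_1^*=0$. Let $T^\star=d\omega^\star(\xi^*)$. By Lemma \ref{gam}, $\pa_{I_m}\gamma_2^{kdv}=8\sum_nI_n\pa_{I_m}\omega^\star_n$. So the cases $m\ge1$, $\nu=1$ say that
\[
\sum_nT^\star_{nm}v_n=0,\qquad v_n:=k_n^*+8\mu\xi_n^* .
\]
Passing to the limit in Theorem \ref{twist} and using the symmetry of $T^\star$, we get
\[
|T^\star_{nm}+6\delta_{nm}|\le C\min(n,m)^{3/2}\max(n,m)^{-3}.
\]
Hence a bound $v_n=O(n^s)$ with $-2<s<2$ improves to $v_n=O(n^{s-1/2})$. Starting from $s=3/2$ we arrive at $v\in\ell^2$. By (N2), $v=0$. Now \eqref{limit} with $m=1$, $\nu=2$ reduces to $8\mu T^\star_{11}=0$. By (N2) again, $\mu=0$, and so $k^*=0$. Finally, the case $\nu=0$ gives $p_3^*=0$. This contradicts \eqref{unit}.
\end{proof}

\begin{proposition}\label{meas}
For $j\ge j_0$ we have $\PP(\G_j\setminus\G_{j+1})\le\delta_j^{1/4}$.
\end{proposition}

\begin{proof}
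Write $\delta=\delta_j$. Fix $k\in\K_j$, let $i$ be the first index with $\eta_i\le\delta^4$, and put $g=k\cdot\omega^i$. Suppose that $\xi\in\G_j$ and $|k\cdot\omega^j(\xi)|<\delta$. By Proposition \ref{trans}, \eqref{par} and \eqref{tele}, there are $m\le d_j$ and $\nu\in\{1,2\}$ with
\begin{equation}\label{bad}
|g(\xi)|\le2\delta,\qquad|\pa^\nu_{I_m}g(\xi)|\ge\delta^\kappa/2 .
\end{equation}

Fix $m$, $\nu$ and all coordinates other than $\xi_m$. Around each point of $\G_j$, the function $g$ is holomorphic in $I_m$ on a disc of radius $h_i^2d_j^{-2A-1}$. The inverse of this radius is $O(\delta^{0-})$, and $g-\sum k_nn^3=O(\delta^{0-})$ on the disc. We can therefore divide the range of $\xi_m$ into $O(\delta^{0-})$ intervals with the following property: if an interval contains a point of $\G_j$ satisfying \eqref{bad}, then $g$ is defined on all of it, and $|\pa^\nu_{I_m}g|\ge\delta^\kappa/4$ there. In such an interval the set $\{|g|\le2\delta\}$ has length at most $C\delta^{(1-\kappa)/2}$.

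By \eqref{adm} and \eqref{par}, the density of $\PP_m$ is at most $\mathtt b\delta^{-\kappa}$. By Fubini's theorem, the points of $\G_j$ satisfying \eqref{bad} have probability $O(\delta^{1/2-})$. By Lemma \ref{cauchy}(ii) there are $O(\delta^{0-})$ triples $(k,m,\nu)$, and the claim follows.
\end{proof}

\section{Summary of the proof of Theorem \ref{main}}\label{sec6}

Choose $j_0$ so large that Propositions \ref{iter} and \ref{trans} apply and $\sum_{j\ge j_0}\delta_j^{1/4}\le\vartheta/2$. Then choose $\e_0$. By Proposition \ref{meas}, the set $\G_\e=\bigcap_j\G_j$ has probability at least $1-\vartheta$. Fix $\xi\in\G_\e$ and restrict all stages to
\[
c=\xi_0,\qquad y=0,\qquad z_{\pm n}(\theta)=\sqrt{n\xi_n}\,e^{\pm\ii\theta_n}.
\]

\noindent
{\em Convergence.} The increments of $V^j$ and $\beta_0^j$ satisfy \eqref{decay} with $t=\eta_j^{0.7}$. So these functions converge uniformly, with all derivatives in $x$ and along constant fields $\sum v_l\pa_{\theta_l}$ with $|v_l|\le l^3$. Call the limits $V$ and $\beta_0$, and put $U=\tau_{\beta_0}V$. Since $(\sum l|k_l|)^\sigma\le\sum l^\sigma|k_l|$, the function $U(\theta)$ is of Gevrey class $1/\sigma$. By (S3), $\omega_n^j/n$ converges uniformly in $n$ to a limit $\omega_n/n$, and $\M^j$ converges to an isomorphism $\M(\theta)$. Passing to the limit in (S2) gives (T3) and
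\begin{equation}\label{inv}
\omega\cdot\pa_\theta U=X_0(U),\qquad\omega\cdot\pa_\theta\beta_0=g_0(0,U)-\av{g_0(0,U)}.
\end{equation}
In particular, $t\mapsto U(\theta+t\omega)$ solves \eqref{pde}.

A finitely supported $k\ne0$ belongs to $\K_j$ for all large $j$. For such $j$,
\[
|k\cdot\omega|\ge\delta_j-C_k\eta_j^{0.7}>0 .
\]
The sequences in (S1), continued beyond $j_*$, converge to $U_\xi^{kdv}$ and $\omega^{kdv}(\xi)$ with the same bounds on their increments. Since $\eta_{j_*}^{5.1}<|\e|$, we have $\eta_{j_*}^{0.7}\le|\e|^{1/8}$. This proves (T2).

\smallskip\noindent
{\em Injectivity.} Suppose that $U(\theta^0+\theta')=U(\theta^0)$. Smooth solutions of \eqref{pde} are unique, by the $L^2$ energy estimate, and the linear flow is minimal. Hence $\theta'$ is a period of $U$. By \eqref{inv}, $\beta_0(\cdot+\theta')-\beta_0$ is constant, and its average is zero. So $\theta'$ is a period of $\beta_0$, of $V$, and of
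\[
\nabla_{\theta_n}V=\M(\theta)\,\pa_{\theta_n}z(\theta).
\]
As $\e\to0$, the differences $V-\xi_0-\Psi(z)$ and $\M-d\Psi(z)$ tend to zero, uniformly in $\theta$ and $\xi$. The map $d\Psi\circ\Psi^{-1}$ is uniformly continuous on compact sets. For small $\e_0$ we therefore get $\|\M(\theta)^{-1}\M(\theta+\theta')-{\rm Id}\|\le1/2$. This operator maps $\pa_{\theta_n}z(\theta+\theta')$ to $\pa_{\theta_n}z(\theta)$. Since $\xi_n>0$, it follows that $|e^{\ii\theta'_n}-1|\le1/2$. The same holds for all multiples of $\theta'$, so $\theta'=0$. As $\T^\N$ is compact, (T1) is proved.

\smallskip\noindent
{\em The torus is Lagrangian.} Let $Y_m$ be the radial field of Section \ref{sec4}. For fixed $m$, Lemma \ref{cauchy}(i) and (S3) show that $Y_mU^j$ and $Y_m\omega_l^j/l$ converge as above. With $L=dX_0(U)$, the limits satisfy
\[
(\omega\cdot\pa_\theta-L)\pa_{\theta_n}U=0,\qquad(\omega\cdot\pa_\theta-L)Y_mU=-\sum_l(Y_m\omega_l)\pa_{\theta_l}U .
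\]
Hence $\W(\pa_{\theta_n}U,\pa_{\theta_m}U)$ is invariant under the flow, and so it is constant. Its average vanishes, so the torus is isotropic. It follows that $\W(\pa_{\theta_n}U,Y_mU)$ is constant too. By \eqref{var} it equals $\delta_{nm}\xi_n$. Since $\M(\theta)$ is an isomorphism, the vectors $\pa_{\theta_n}U$ and $Y_nU$, divided by $\sqrt{n\xi_n}$, form a Riesz basis of $H^0_0$. Expanding in this basis a vector which is $\W$-orthogonal to all $\pa_{\theta_n}U$, we obtain (T4). \hfill$\square$

\appendix

\section{Birkhoff map}\label{appA}

We quote the following results, rescaled to the period $2\pi$. Items (B1) and (B2) are in \cite{KP}, (B3) is in \cite{KST}, and (B4) is in \cite[Theorem 1.2]{KMol}. See also \cite[Appendix A]{KM}.

\begin{theorem}
There is a map $\Psi:h^0_0\to H^0_0$ with the following properties.
\begin{description}
\item[{\rm(B1)}] For each integer $s\ge0$, $\Psi:h^s_0\to H^s_0$ is a real analytic diffeomorphism. It is symplectic, that is, $\W(\pa_n\Psi,\pa_m\Psi)=\delta_{n,-m}/(\ii n)$.
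\item[{\rm(B2)}] $\frac12[\Psi(z)^2]=\sum nI_n$. Consequently $\tau_s\Psi(z)=\Psi((e^{\ii ns}z_n)_n)$.
\item[{\rm(B3)}] The map $z\mapsto\Psi(z)-\sum z_ne_n$ is real analytic from $h_0^1$ to $H^2_0$.
\item[{\rm(B4)}] For $\e=0$, $H\circ\Psi=\sum n^3I_n+H^\star(I)$. The map $\omega^\star=\nabla H^\star$ is real analytic from the positive cone of $\ell^2$ to $\ell^2$. The operator $d\omega^\star(I)+6\,{\rm Id}$ is compact. Moreover $\omega^\star(0)=0$ and $d\omega^\star(0)=-6\,{\rm Id}$.
\end{description}
\end{theorem}

By Galilean invariance, $\omega_n^{kdv}=n^3+6I_0n+\omega_n^\star$.

\begin{lemma}\label{lemA}
There is $\alpha>0$, depending only on $\Q$ and $f$, such that the following holds for any $M\ge10$ and small $\eta_0$. On $D^0_0(\xi)$, $\xi\in\Q$, and at all truncations of its points, $\Psi$ and $\omega^\star$ are holomorphic and bounded. The points $(x+y,c+\Psi(z)(x))$ lie in a fixed compact subset of the domain of holomorphy of $f$. Moreover
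\[
\|\Psi\|_{3M}+\|(d\Psi)^{\pm1}\|\le C,\qquad\|\Psi(z)-\Psi(\pi_jz)\|_{3M}\le CN_j^{1-M},\qquad\|\pa_n\Psi-e_n\|_0\le\frac C{|n|},
\]
where $d\Psi$ acts from $h_0^0$ to $H^0_0$.
\end{lemma}

\begin{proof}
The set of real $z$ with $|z_n|\le\mathtt Re^{-\mathtt a|n|^\sigma}$ is convex, compact in $h^1_0$, and stable under truncation. On a small complex $h^1_0$-neighbourhood of it, the maps in (B1) with $s\le1$, (B3) and (B4) are holomorphic with bounded derivatives, and $(d\Psi)^{-1}$ is bounded. If $\alpha$ and $h_0$ are small, then $z$ lies in this neighbourhood whenever $(c,y,z)\in D_0^0(\xi)$. Indeed, the high modes are small, and each of the remaining pairs $(z_n,z_{-n})$ is close to the real circle $|z_n|^2=n\xi_n$. This choice of $\alpha$ does not depend on $M$.

Differentiating (B2) $3M$ times in $s$ shows that $\Psi$ is bounded and Lipschitz from bounded subsets of $h^{3M}_0$ in this neighbourhood to $H^{3M}$. Since $|z_n|\le C|n|^{-4M}$, the bounds in $H^{3M}$ follow. By (B3), the Fourier modes $|l|\ge|n|/2$ of $\pa_n\Psi-e_n$ have $H^0$-norm $O(1/|n|)$. By (B2), $(\pa_x-\ii n)\pa_n\Psi=\sum_m\ii mz_m\pa_m\pa_n\Psi$, which is bounded in $H^0$. This gives the same estimate for the modes $|l|<|n|/2$.
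\end{proof}

\section{Floquet solutions}\label{appB}

We consider complex pairs $(y,u)$ for which $(x+y,u(x))$ stays in a fixed compact subset of the domain of holomorphy of $f$. A holomorphic map $S(y,u)$ is {\em of order $p$} if, for each $s\ge1$, it maps bounded subsets of $H^{s+p}$ to bounded subsets of $H^s$, and if $S(y+t,\tau_tu)=\tau_tS(y,u)$. Then $\dot S:=dS[X_y(u)]$ is of order $p+3$. Put $a=F_y''(x,u)$.

\begin{lemma}\label{formal}
There are formal series
\[
\psi(\zeta)=1+\sum_{l\ge1}\psi^{(l)}\zeta^{-l},\qquad G(\zeta)=-\zeta^3+\sum_{l\ge0}(-1)^lg_l\,\zeta^{1-2l},
\]
with $\psi^{(l)}$ of order $2l$ and scalar $g_l$ of order $4l$, real at real $(y,u)$ and polynomial in $\e$, such that
\begin{gather}
\dot\psi+G\psi=(\zeta+\pa_x)\big(-(\zeta+\pa_x)^2+a\big)\psi,\label{psi}\\
\zeta\big[\psi(-\zeta)\,(\zeta+\pa_x)^{-1}\psi(\zeta)\big]=1 .\label{norm}
\end{gather}
One has $g_0=[a]$ and $g_1=0$. If $\e=0$ and $[u]=0$, then $g_2=4[u^3]$.
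\end{lemma}

\begin{proof}
We first solve \eqref{psi} with $\psi=\exp(\pa_x^{-1}v)$, where $v=\sum_{l\ge1}v_l\zeta^{-l}$ has zero mean, and with $G=-\zeta^3+\sum_{l\ge-1}G_l\zeta^{-l}$. The equation becomes
\[
\pa_x^{-1}\dot v+G+\zeta^3=-3\zeta^2v-3\zeta(v^2+v_x)-v^3-3vv_x-v_{xx}+\zeta a+av+a_x .
\]
Consider the coefficient of $\zeta^{2-l}$. Its mean determines $G_{l-2}$, and the rest determines $v_l$. By induction, both are of order $2l$. The first steps give
\begin{gather*}
G_{-1}=[a],\qquad v_1=\tfrac13(a-[a]),\qquad G_0=0,\qquad v_2=0,\qquad G_1=0,\\
3v_3=-\pa_x^{-1}\dot v_1-\pa_x^2v_1+[a]v_1,\qquad G_3=-[3v_1v_3+v_1^3].
\end{gather*}
If $\e=0$ and $[u]=0$, then $v_1=2u$, $v_3=-2(u^2-[u^2])$ and $G_3=4[u^3]$.

Let $\nu(\zeta)=1+\cdots$ be the left side of \eqref{norm}. Integration by parts shows that $\nu$ is even and, by \eqref{psi}, that $\dot\nu+(G(\zeta)+G(-\zeta))\nu=0$. Replacing $\psi$ by $\nu^{-1/2}\psi$ achieves \eqref{norm} and replaces $G$ by its odd part.
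\end{proof}

For an even integer $K\ge10$ and $n\ne0$ define
\[
\psi_n=1+\sum_{l=1}^K\frac{\psi^{(l)}}{(\ii n)^l},\qquad\Omega_n=n^3+\sum_{l=0}^{K/2}g_ln^{1-2l},\qquad\varphi_n=e_n\psi_n-[e_n\psi_n].
\]
Then $\varphi_n(y+s,\tau_su)=e^{-\ii ns}\tau_s\varphi_n(y,u)$.

\begin{lemma}\label{wkb}
Uniformly for $u$ in bounded subsets of $H^{3K}$,
\begin{gather*}
\|\varphi_n-e_n\|_0\le C/|n|,\qquad\|d\varphi_n[w]\|_0\le C\|w\|_{2K+1},\\
\|\dot\varphi_n+\ii\Omega_n\varphi_n-dX_y(u)\varphi_n\|_0+|\ii n\W(\varphi_n,\varphi_{-n})-1|\le C|n|^{4-K}.
\end{gather*}
\end{lemma}

\begin{proof}
The first line follows from the orders of the $\psi^{(l)}$. The functions $\psi^{(l)}$, $l\le K$, are bounded in $H^K$, and the $\dot\psi^{(l)}$ in $H^{K-3}$. The truncated series therefore satisfy \eqref{psi} at $\zeta=\ii n$ up to $O(|n|^{2-K})$. Also $[e_n\psi_n]=O(|n|^{-K})$ and $[e_n\dot\psi_n]=O(|n|^{3-K})$, so removing the mean costs $O(|n|^{3-K})$. For the last estimate, integrate by parts $K$ times in $\pa_x^{-1}(e_n\psi_n)$ and use \eqref{norm}.
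\end{proof}

\section{Asymptotic expansions of the KdV frequencies}\label{appC}

In this appendix $\e=0$, and $\gamma_l^{kdv}=\av{g_l(c+\Psi(z))}$. For finite gap potentials the frequencies were expanded in powers of $1/n$ in \cite[Appendix C]{KM}. We need a version which is uniform in the number of gaps, and some information on the coefficients.

\begin{lemma}\label{rot}
Let $z$ be a truncation, as in Lemma \ref{lemA}, with $z_m=0$ for $|m|\ge n$. Then
\[
\omega_n^{kdv}=n^3+\sum_{l\le M/2}\gamma_l^{kdv}n^{1-2l}+O(n^{5-M}).
\]
\end{lemma}

\begin{proof}
We may assume that $n$ is large. Since $z_{\pm n}=0$, the function $\phi=\pa_n\Psi$ satisfies $(Z+\ii\omega_n^{kdv}-dX_0)\phi=0$, where $Z$ is the KdV vector field. Put $\varpi=\ii n\W(\phi,\varphi_{-n})$, with $K=M$. We have $\|\ii n\pa_x^{-1}\varphi_{-n}+e_{-n}\|_0\le C/n$, so $\varpi=1+O(1/n)$ by Lemma \ref{lemA}. By Lemma \ref{wkb},
\[
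Z\log\varpi=\ii(\Omega_n-\omega_n^{kdv})+O(n^{5-M}).
\]
The average of the left side over the rotations vanishes.
\end{proof}

As $M$ is arbitrary here, $\gamma_l^{kdv}$ does not depend on $I_0$ for $l\ge1$.

\begin{lemma}\label{gam}
One has $\gamma_2^{kdv}=8\big(\sum_nI_n\omega_n^\star-H^\star\big)$. For $l\ge2$ and $m\ge1$,
\[
\pa_{I_m}^2\gamma_l^{kdv}(0)=-48(l-1)m^{2l-4}.
\]
\end{lemma}

\begin{proof}
Let $I_0=0$. On a KdV torus,
\[
\sum_n\omega_n^{kdv}I_n=\tfrac12\av{\W(X_0(u),u)}=H+\tfrac12\av{[u^3]}.
\]
The first formula now follows from $g_2=4[u^3]$.

For the second, let $I_m$ be the only nonzero action. By the first formula and (B4), $\gamma_2^{kdv}=-24I_m^2+O(I_m^3)$. Let $\lambda_0$ be the bottom of the spectrum of $-\pa_x^2+u$. Let $p(\lambda)$ and $W(\lambda)$ be the Abelian integrals of the second kind on the spectral curve which vanish at $\lambda_0$, have zero period around the open gap, and have their only pole at infinity, where
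\[
p=\lambda^{1/2}+O(\lambda^{-3/2}),\qquad W=4\lambda^{3/2}+O(\lambda^{-1/2}).
\]
We use two classical facts. First, by \cite{MO}, the map $\sqrt{\lambda-\lambda_0}\mapsto p$ is conformal from the plane, cut along the two preimages of the gap, onto the plane with two slits $\pm\frac m2+\ii[-\mathsf h,\mathsf h]$. Here $\mathsf h\to0$ as $I_m\to0$. Second, for $n>m$ the frequency $\omega_n^{kdv}$ is the value of $2W$ at $p=n/2$ (cf.\ \cite[Section 2]{KT} and \cite[Appendix C]{KM}).

The function $g(p)=W-4p^3$ is holomorphic off the slits and vanishes at infinity, and $\omega_n^\star=2g(n/2)$. The real part of $W$ is constant on the gap. Hence ${\rm Re}\,g={\rm const}\pm6mv^2$ at $p=\pm\frac m2+\ii v$. Put
\[
\Theta(s)=\big(\sqrt{s^2+\mathsf h^2}-s\big)^2,\qquad\tilde g(p)=-3m\big(\Theta(p-\tfrac m2)-\Theta(p+\tfrac m2)\big).
\]
We have ${\rm Re}\,\Theta(\ii v)=\mathsf h^2-2v^2$ for $|v|\le\mathsf h$, and $\Theta(s)=\mathsf h^4/(4s^2)+O(\mathsf h^6)$ for $|s|\ge1/4$. So ${\rm Re}(g-\tilde g)$ varies by $O(\mathsf h^5)$ on each slit.

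The image of $g-\tilde g$ is bounded, connected, and contains $0$. By the open mapping theorem, every vertical line which meets it also meets the image of a slit. Thus ${\rm Re}(g-\tilde g)=O(\mathsf h^5)$ everywhere, and each Laurent coefficient of $g-\tilde g$ at infinity is $O(\mathsf h^5)$. The leading term of $2\tilde g(n/2)$ is $-24m^2\mathsf h^4n/(n^2-m^2)^2$. By Lemma \ref{rot},
\[
\gamma_l^{kdv}=-24(l-1)m^{2l-2}\mathsf h^4+O(\mathsf h^5).
\]
So $\gamma_l^{kdv}/\gamma_2^{kdv}\to(l-1)m^{2l-4}$ as $I_m\to0$, and the claim follows.
\end{proof}

\begin{lemma}\label{nondeg}
$\PP$-almost every $\xi\in\Q$ is nondegenerate in the following sense.
\begin{description}
\item[{\rm(N1)}] For every $L\ge2$, the matrix $\big(\pa^2_{I_m}\gamma_l^{kdv}(\xi)\big)_{1\le m<L,\ 2\le l\le L}$ is invertible.
\item[{\rm(N2)}] The operator $d\omega^\star(\xi)$ is invertible on $\ell^2$, and $\pa_{I_1}\omega_1^\star(\xi)\ne0$.
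\end{description}
\end{lemma}

\begin{proof}
Consider one of these countably many conditions. By Lemma \ref{lemA}, \eqref{poly} and (B4), the functions involved are holomorphic near $\Q$ for the norm $\sup_n(n+1)^B|\xi_n|$, if $B$ is large. Locally, the condition fails exactly on the zero set of a holomorphic function $g$. For the invertibility of $d\omega^\star$, this function is the determinant of a finite dimensional reduction, which exists by the compactness in (B4). The set $\Q$ is compact for this norm, so finitely many such $g$ suffice.

The condition holds at $\xi=0$, by (B4), Lemma \ref{gam} and Vandermonde's formula. By analyticity, and the analytic Fredholm theorem in the case of $d\omega^\star$, it fails at only finitely many points of each segment $\{t\xi:0\le t\le1\}$. Points of $\Q$ are limits of their truncations in the above norm. It follows that at each zero of $g$ in $\Q$, some partial derivative of $g$ of finite order is nonzero.

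The zeros are therefore covered by the countably many sets $\{\pa^\nu g=0,\ \pa_{I_m}\pa^\nu g\ne0\}$, where $\nu$ is a finite multi-index. Each of these sets meets every line in the direction of $I_m$ in a discrete set. By Fubini's theorem it is $\PP$-null.
\end{proof}

\end{document}
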